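\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\eps{\varepsilon}

\begin{document}

\title[Nonlocal equations with rough kernels]{Entire solutions to nonlocal equations with rough kernels in $\R^2$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded Lipschitz stable solutions of $Lu=f(u)$ in $\R^2$ are 1D whenever the kernel of $L$ is comparable to a radially nonincreasing function, up to a remainder with finite second moment. The kernel is only measurable, its tail may be arbitrarily heavy, and no Harnack inequality is assumed. In $\R^3$ we obtain the same conclusion for stable solutions when the kernel is comparable to $|y|^{-4}$, and for monotone solutions for a large class of kernels with integrable first moment at infinity.
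\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{pb}
Lu=f(u)\quad\text{in }\R^n,\qquad n=2,3,
\end{equation}
where
\[
Lu(x)={\rm PV}\int_{\R^n}\bigl(u(x)-u(x+y)\bigr)K(y)\,dy .
\]
We ask for which kernels $K$ the bounded stable solutions are 1D, that is, functions of a single Euclidean variable.

For $L=-\Delta$ the question originates in De Giorgi's conjecture. It was settled in the plane in \cite{BCN,GG}, and for monotone solutions in $\R^3$ in \cite{AC,AAC}. For the Allen--Cahn nonlinearity, the recent preprints \cite{CFFFS,LLW} classify the stable solutions in $\R^3$, and \cite{OA} announces the classification up to dimension seven.

For $L=(-\Delta)^s$, the planar case is due to Cabr\'e and Sol\`a-Morales \cite{CSM}, Cabr\'e and Sire \cite{CS}, and Sire and Valdinoci \cite{SiV}. In $\R^3$, monotone solutions were treated by Cabr\'e and Cinti \cite{CC1,CC2} for $s\ge\frac12$, and stable solutions by Figalli and Serra \cite{FiS} for $s=\frac12$. See \cite{DFV,CCS} for Allen--Cahn nonlinearities and $s<\frac12$. These works use the extension problem or the smoothness of the kernel.

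For general kernels there are two groups of results. The first concerns short-range interactions in $\R^2$. Ros-Oton and Sire \cite{RS} proved that stable solutions are 1D if $K$ has compact support and $L$ satisfies a Harnack inequality and a H\"older estimate; see also the joint paper with Hamel and Valdinoci \cite{HRSV}. Fazly and Sire \cite{FaS} dispensed with the Harnack inequality for kernels that are comparable to a power near the origin and satisfy $\int_{B_{2r}\setminus B_r}K\le Cr^{-\theta}$ with $\theta>3$. The second group \cite{CSV,Bu,CCS} reaches long-range interactions through the domain variations of Savin and Valdinoci \cite{SaV}, and requires bounds on two derivatives of $K$.

Neither approach covers the basic class of measurable kernels with
\begin{equation}\label{L0}
\lambda|y|^{-n-2s}\le K(y)\le\Lambda|y|^{-n-2s},\qquad s\in(0,1),
\end{equation}
for which, as far as we know, the problem was open even in the plane. The three-dimensional problem for compactly supported kernels was left open in \cite{HRSV} and \cite{FG}. We treat both here.

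\subsection*{Assumptions on the kernel}

We use the following conditions.
\begin{itemize}
\item[(K1)] $K\ge0$ is measurable, even, not zero a.e., and $\int\min(1,|y|^2)K(y)\,dy<\infty$.
\item[(K2)] There are a nonincreasing function $k:(0,\infty)\to[0,\infty)$, a constant $\Lambda\ge1$, and an even function $K_*\ge0$ with $\int|y|^2K_*(y)\,dy<\infty$, such that
\[
k(|y|)\le K(y)\le\Lambda\,k(|y|/\Lambda)+K_*(y).
\]
\item[(K3)] $K(y)\ge\lambda|y|^{-n-2s}$ in $B_{r_0}$, for some $\lambda,r_0>0$ and $s\in(0,1)$.
\end{itemize}
Condition (K2) holds, with $k\equiv0$, for every kernel with finite second moment. It holds for \eqref{L0}. It also holds for every kernel comparable to a radially nonincreasing one, however slowly this decays; a tail such as $|y|^{-n}\log^{-2}|y|$ is allowed. Condition (K3) is used only for regularity.

Throughout, $f$ is locally Lipschitz and $f'$ is any locally bounded Borel representative of its derivative. We write
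\[
\E(v_1,v_2)=\frac12\iint\bigl(v_1(x)-v_1(z)\bigr)\bigl(v_2(x)-v_2(z)\bigr)K(x-z)\,dx\,dz .
\]

\begin{defi}
A \emph{solution} is a function $u\in W^{1,\infty}(\R^n)$ that satisfies \eqref{pb} in the sense of distributions. It is \emph{stable} if
\[
Q(\xi):=\E(\xi,\xi)-\int f'(u)\xi^2\ge0\qquad\text{for all }\xi\in C_c^\infty(\R^n).
\]
It is \emph{monotone} if $\partial_eu\ge0$ and $\partial_eu\not\equiv0$ for some direction $e$.
\end{defi}

Monotone solutions are stable, and under (K3) every bounded distributional solution is Lipschitz; see Lemma \ref{reg}. The main theorem reads as follows.

\begin{thm}\label{thm1}
Let $n=2$ and let $K$ satisfy {\rm(K1)} and {\rm(K2)}. Then every stable solution of \eqref{pb} is either constant or a strictly monotone 1D function.
\end{thm}

The case $k\equiv0$ already contains the theorem of \cite{RS}, whose H\"older estimate makes bounded solutions Lipschitz. In dimension three we prove two further results.

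\begin{thm}\label{thm2}
Let $n=3$ and let $K$ satisfy {\rm(K1)} and {\rm(K2)} with $k(r)=\lambda(1+r)^{-4}$, $\lambda>0$. Then every stable solution of \eqref{pb} is either constant or a strictly monotone 1D function.
\end{thm}

\begin{thm}\label{thm3}
Let $n=3$, let $f\in C^1$, and let $K$ satisfy {\rm(K1)}, {\rm(K2)} and $\int_{|y|>1}|y|K(y)\,dy<\infty$. Assume also that either $K_*\equiv0$ or {\rm(K3)} holds. Then every monotone solution of \eqref{pb} is 1D.
\end{thm}

For Lipschitz $f$, Theorem \ref{thm2} extends the result of \cite{FiS} to rough kernels. Theorem \ref{thm3} applies to the three-dimensional versions of both the convolution kernels and the truncated fractional kernels of \cite[Theorem 1.2]{HRSV}. For the class \eqref{L0}, the three theorems give:

\begin{cor}\label{cor}
Let $K$ be even and satisfy \eqref{L0}, let $f\in C^1$, and let $u$ be a bounded distributional solution of \eqref{pb}. Then $u$ is 1D in each of the following cases:
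\begin{itemize}
\item[(i)] $n=2$, $s\in(0,1)$, and $u$ is stable;
\item[(ii)] $n=3$, $s=\frac12$, and $u$ is stable;
\item[(iii)] $n=3$, $s\in[\frac12,1)$, and $u$ is monotone.
\end{itemize}
\end{cor}

Some regularity of $u$ has to be assumed in Theorem \ref{thm1}. If $\|K\|_{L^1}$ is small and $f(u)=u-u^3$, the contraction principle gives a stable bounded solution uniformly close to any prescribed measurable function with values $\pm1$; compare \cite{BC}. We do not know whether (K2) can be removed.

Our starting point is the stability inequality tested with a cutoff of $|\partial_eu|$. This is a nonlocal form of the inequality of Sternberg and Zumbrun \cite{SZ}, used in \cite{FaS}. It controls the interaction between the positive and negative parts of $\partial_eu$. The idea of combining this control with the divergence theorem to bound $\int|\partial_eu|$ is due to Cinti, Serra and Valdinoci \cite{CSV}, who apply it at the scale of the cutoff. The new point is to apply it at all smaller scales at once, down to the mean distance between the layers of $u$. The resulting gain replaces the smoothness of $K$.

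Theorem \ref{thm1} is proved in Section \ref{s2}, and Theorems \ref{thm2} and \ref{thm3} in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the auxiliary facts on positivity and regularity; it does not depend on the other sections.

\section{Proof of the main result}\label{s2}

In this section $n\ge2$, $K$ satisfies (K1), and $u$ is a stable solution. Fix a unit vector $e$ and set
\[
w=\partial_eu,\qquad V=f'(u),\qquad D(x)=\int\bigl(u(x)-u(z)\bigr)^2K(x-z)\,dz .
\]
These three functions are bounded, and $Lw=Vw$ in the sense of distributions. Constants $C,c>0$ may depend on $n$, $K$, $f$ and $u$, but never on radii or centers of balls. In double integrals we write $K$ for $K(x-z)$ and $\delta v$ for $v(x)-v(z)$.

The symbol of $L$ is $m(\theta)=\int(1-\cos\theta\cdot y)K(y)\,dy\le C(1+|\theta|^2)$. Hence $C_c^\infty$ is dense in the Hilbert space $\mathcal H=\{\xi\in L^2:\E(\xi,\xi)<\infty\}$. It follows that $Q\ge0$ on $\mathcal H$, and that its bilinear form $Q(\cdot,\cdot)$ satisfies the Cauchy--Schwarz inequality.

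By a \emph{cutoff} we mean a Lipschitz function $\eta:\R^n\to[0,1]$ such that $\eta$ and $\nabla\eta$ decay at least exponentially. We show below that $\eta w\in\mathcal H$.

The theorem is a combination of two propositions. The first is a Liouville property in the spirit of \cite{BCN,AC}, formulated through the null sequences of criticality theory \cite{PT}.

\begin{prop}\label{step1}
Suppose that there are cutoffs $\eta_j$ such that
\begin{equation}\label{null}
\eta_j\to1\ \text{pointwise},\qquad\sup_jQ(\eta_jw)<\infty .
\end{equation}
Then $w>0$ a.e., or $w<0$ a.e., or $w=0$ a.e. If such cutoffs exist for every $e$, then $u$ is constant or a strictly monotone 1D function.
\end{prop}

The second provides the cutoffs.

\begin{prop}\label{step2}
Assume {\rm(K2)}, and suppose that for all $R\ge1$ and $x_0\in\R^n$
\begin{equation}\label{growth}
\int_{|y|>R}K\le CR^{2-n},\qquad\int_{B_R(x_0)}D\le CR^2 .
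\end{equation}
If $K_*\not\equiv0$, suppose also that
\begin{equation}\label{growth2}
\int_{B_R(x_0)}|\nabla u|^2\le CR^2 .
\end{equation}
Then there are cutoffs satisfying \eqref{null}.
\end{prop}

Fix an even function $0\le\chi\in C_c^\infty(B_{1/2})$ with $\int\chi=1$. For $\rho>0$ put $\chi_\rho=\rho^{-n}\chi(\cdot/\rho)$, and write $v_\rho=v*\chi_\rho$ for any other function $v$. Both propositions rest on the next lemma.

\begin{lem}\label{basic}
For every cutoff $\eta$, the functions $\eta w$ and $\eta|w|$ belong to $\mathcal H$, and
\begin{gather}
Q(\eta w)=\frac12\iint(\delta\eta)^2\,w(x)w(z)\,K,\label{id1}\\
Q(\eta w)=Q(\eta|w|)+4\iint(\eta w^+)(x)\,(\eta w^-)(z)\,K.\label{id2}
\end{gather}
\end{lem}

\begin{proof}
Let $v$ be smooth and bounded, with bounded derivatives. The algebraic identity
$(\delta(\eta v))^2=\delta v\,\delta(\eta^2v)+v(x)v(z)(\delta\eta)^2$ gives
\[
\E(\eta v,\eta v)=\int\eta^2vLv+\frac12\iint(\delta\eta)^2v(x)v(z)K .
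\]
Note that $\E(\eta,\eta)<\infty$ and $Lw_\rho=(Vw)_\rho$. Taking $v=w_\rho-w_{\rho'}$ and using dominated convergence, we see that $\eta w_\rho$ is Cauchy in $\mathcal H$ as $\rho\to0$. Taking $v=w_\rho$ and passing to the limit gives \eqref{id1}. Finally, \eqref{id2} follows from $(\alpha-\beta)^2-(|\alpha|-|\beta|)^2=4(\alpha^+\beta^-+\alpha^-\beta^+)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
If $\xi\in C_c^\infty$, then $L\xi\in L^1$, and so
\[
Q(\eta_jw,\xi)=\int\eta_jw\,(L\xi-V\xi)\longrightarrow\int w\,(L\xi-V\xi)=0 .
\]
By density, \eqref{null} and the Cauchy--Schwarz inequality, $Q(\eta_jw,\xi)\to0$ for every $\xi\in\mathcal H$. After passing to a subsequence, we may therefore assume that $|Q(\eta_iw,\eta_jw)|\le2^{-j}$ for $i<j$.

The cutoffs $\bar\eta_N=\frac1N\sum_{j\le N}\eta_j$ tend to $1$ pointwise and satisfy $Q(\bar\eta_Nw)\le C/N$. By \eqref{id2}, $Q(\bar\eta_N|w|)\to0$ as well. Hence, for $\xi\in C_c^\infty$,
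\[
\int|w|\,(L\xi-V\xi)=\lim_NQ(\bar\eta_N|w|,\xi)=0 .
\]
Thus $w^+$ and $w^-$ both solve the linearized equation. By Lemma \ref{reg}(i), each of them is positive a.e. or zero a.e. This proves the first assertion.

If it holds for every $e$, then $\partial_eu\equiv0$ for every $e$ orthogonal to the vector $\int_{B_1}\nabla u$. The second assertion follows.
\end{proof}

We turn to Proposition \ref{step2}. Assume (K2) and $w\not\equiv0$. We may take $k$ right-continuous. Since $k(\infty)=0$, the nonnegative measure $d\mu(\rho)=-\rho^n\,dk(\rho)$ on $(0,\infty)$ satisfies
\begin{equation}\label{mu}
k(|y|)=\int\rho^{-n}\mathbf 1_{B_\rho}(y)\,d\mu(\rho),\qquad\mu\bigl((R,\infty)\bigr)\le C\int_{|y|>R/2}K .
\end{equation}
For a cutoff $\eta$, define
\[
P_\eta(\rho)=\int(\eta w^+)_\rho\,(\eta w^-)_\rho\,dx .
\]
Since $\chi_\rho*\chi_\rho\le C\rho^{-n}\mathbf 1_{B_\rho}$ and $k(|y|)\le K(y)$, stability and \eqref{id2} give
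\begin{equation}\label{P}
\int P_\eta(\rho)\,d\mu(\rho)\le C\,Q(\eta w).
\end{equation}
We will use this together with the pointwise identity
\begin{equation}\label{split}
(|w|_\rho)^2=4(w^+)_\rho(w^-)_\rho+(w_\rho)^2 .
\end{equation}
The last term is small, because
$w_\rho(x)=\int(u(z)-u(x))\,\partial_e\chi_\rho(x-z)\,dz$, and therefore
\begin{equation}\label{cancel}
\rho^2w_\rho(x)^2\le C\rho^{-n}\int_{B_\rho(x)}\bigl(u(x)-u(z)\bigr)^2dz\le C .
\end{equation}

The size of $w$ at scale $R$ is measured by
\[
a(R)=\sup_{\rho\ge R}\ \sup_{x\in\R^n}\ \rho^{-n}\int_{B_\rho(x)}|w| .
\]
This function is positive, bounded, continuous and nonincreasing. A ball of radius $\rho\ge R$ is covered by $C(\rho/R)^n$ balls of radius $R$. So there is a point $x_R$ with
\[
\int_{B_R(x_R)}|w|\ge cR^na(R).
\]

\begin{lem}\label{lower}
There is a constant $C_0$ with the following property. If $R>0$ and $\eta$ is a cutoff with $\eta\ge\frac19$ in $B_{2R}(x_R)$, then
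\[
R^na(R)^2\,\mu\bigl([C_0/a(R),R]\bigr)\le C\,Q(\eta w).
\]
The interval is understood to be empty when $C_0/a(R)>R$.
\end{lem}

\begin{proof}
Let $\rho\le R$ and $B=B_{3R/2}(x_R)$. Then $\int_B|w|_\rho\ge cR^na(R)$, and hence $\int_B(|w|_\rho)^2\ge cR^na(R)^2$. By \eqref{split} and \eqref{cancel},
\[
4\int_B(w^+)_\rho(w^-)_\rho\ge R^n\bigl(c\,a(R)^2-C\rho^{-2}\bigr).
\]
If $C_0$ is large, this gives $P_\eta(\rho)\ge cR^na(R)^2$ for $C_0/a(R)\le\rho\le R$. Now apply \eqref{P}.
\end{proof}

\begin{lem}\label{upper}
Under the assumptions of Proposition \ref{step2} there is $\eps\in(0,1)$ such that, for all $R\ge1$ and $x_0\in\R^n$, the cutoff $\eta(x)=\exp(-\eps|x-x_0|/R)$ satisfies
\[
Q(\eta w)\le C+C\,S(R),\qquad S(R):=R^na(R)\int_{(R,\infty)}a\,d\mu .
\]
\end{lem}

\begin{proof}
In this proof $C$ is independent of $\eps$, while $C_\eps$ may depend on it. Covering $\R^n$ by balls of radius $R$, we have for any $g\ge0$
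\begin{equation}\label{cover}
\int\eta^2g\le C_\eps\sup_x\int_{B_R(x)}g .
\end{equation}
By \eqref{id1}, (K2) and \eqref{mu},
\[
Q(\eta w)\le I_*+\Lambda\int I(\rho)\,d\mu(\rho),
\]
where
\begin{align*}
I_*&=\iint(\delta\eta)^2|w(x)||w(z)|\,K_*(x-z),\\
I(\rho)&=\rho^{-n}\iint_{|x-z|<\Lambda\rho}(\delta\eta)^2|w(x)||w(z)| .
\end{align*}

\emph{The remainder.} By symmetry, we may bound $I_*$ by the same integral with $w(x)^2$ in place of $|w(x)||w(z)|$. Since $|\nabla\eta|\le\eta/R$,
\[
\bigl(\eta(x+y)-\eta(x)\bigr)^2\le\frac{|y|^2}{R^2}\int_0^1\eta^2(x+ty)\,dt .
\]
Then \eqref{cover} and \eqref{growth2} give $I_*\le C_\eps\int|y|^2K_*\le C_\eps$.

\emph{The scales $\rho>R$.} Using $(\delta\eta)^2\le\eta^2(x)+\eta^2(z)$ and \eqref{cover}, we find
\[
I(\rho)\le C\,a(\rho)\int\eta^2|w|\le C_\eps R^na(R)\,a(\rho).
\]
These scales contribute at most $C_\eps S(R)$.

\emph{The scales $\rho\le R$.} If $|x-z|<\Lambda\rho$, then $\eta(x)$ and $\eta(z)$ are comparable, and
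\[
(\delta\eta)^2\le C\eps^2\rho^2R^{-2}\,\eta(x)\eta(z).
\]
Moreover $\mathbf 1_{B_{\Lambda\rho}}\le\chi_\rho*\mathbf 1_{B_{(\Lambda+1)\rho}}*\chi_\rho$. Young's inequality and then \eqref{split} yield
\[
I(\rho)\le C\eps^2\frac{\rho^2}{R^2}\int\bigl((\eta|w|)_\rho\bigr)^2
\le C\eps^2P_\eta(\rho)+\frac C{R^2}\int\eta^2\rho^2(w_\rho)^2 .
\]
By the first inequality in \eqref{cancel} and by \eqref{mu}, $\int\rho^2w_\rho(x)^2\,d\mu(\rho)\le CD(x)$. Hence \eqref{P}, \eqref{cover} and \eqref{growth} give
\[
\int_{(0,R]}I\,d\mu\le C\eps^2Q(\eta w)+C_\eps .
\]

Since $Q(\eta w)$ is finite, the term $C\eps^2Q(\eta w)$ can be absorbed once $\eps$ is fixed small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step2}]
The cutoffs of Lemma \ref{upper} with $x_0=0$ tend to $1$ as $R\to\infty$. So it suffices to show that $\liminf_{R\to\infty}S(R)<\infty$.

Suppose instead that $S(R)\to\infty$. Then $\mu((R,\infty))>0$ for every $R$. By \eqref{growth} and \eqref{mu}, $S(R)\le CR^2a(R)^2$ for $R\ge2$, and thus
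\begin{equation}\label{Ra}
R\,a(R)\longrightarrow\infty .
\end{equation}
Lemma \ref{lower} and Lemma \ref{upper} with $x_0=x_R$ give constants $C_1$ and $R_0$ such that
\begin{equation}\label{key}
a(R)\,\mu\bigl([C_0/a(R),R]\bigr)\le C_1\int_{(R,\infty)}a\,d\mu\qquad\text{for }R\ge R_0 .
\end{equation}

If $a_\infty=\lim_{R\to\infty}a(R)$ were positive, \eqref{key} would give
\[
\mu\bigl([C_0/a_\infty,R]\bigr)\le C_1\,\mu\bigl((R,\infty)\bigr)\longrightarrow0 .
\]
Then $\mu$ would have bounded support, which is false. Hence $a(R)\to0$.

Let $R_1\ge R_0$ and $t_1=a(R_1)$. The set $\Omega=\{\rho:a(\rho)<t_1\}$ is a half-line contained in $(R_1,\infty)$, so $0<\mu(\Omega)<\infty$. For $t\in(0,t_1)$, apply \eqref{key} with the largest $R$ for which $a(R)=t$. This gives
\[
\mu\bigl(\{\rho:\ C_0/\rho\le t\le a(\rho)\}\bigr)\le\frac{C_1}t\int_{\{a<t\}}a\,d\mu .
\]
Integrate over $(0,t_1)$ against $dt/t$ and use Fubini's theorem on both sides:
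\[
\int_\Omega\log^+\frac{\rho\,a(\rho)}{C_0}\,d\mu(\rho)
\le C_1\int_\Omega a(\rho)\int_{a(\rho)}^{t_1}\frac{dt}{t^2}\,d\mu(\rho)\le C_1\,\mu(\Omega).
\]
For $R_1$ large, this contradicts \eqref{Ra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
When $n=2$, the conditions \eqref{growth} and \eqref{growth2} hold automatically, because $D$ and $\nabla u$ are bounded and $K$ is integrable outside $B_1$. Apply Propositions \ref{step2} and \ref{step1} in every direction $e$.
\end{proof}

\section{Stable solutions in dimension three}\label{s3}

As in \cite{FiS}, we use a logarithmic cutoff to obtain a sharp $BV$ estimate. Here the estimate closes because Lemma \ref{lower} bounds $Q(\eta w)$ from below by the cube of the normalized total variation, while \eqref{id1} bounds it from above by the square.

\begin{proof}[Proof of Theorem \ref{thm2}]
We keep the notation of Section \ref{s2} and assume $w\not\equiv0$. Let
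\[
N(R)=1+\sup_{0<\rho\le R}\rho\,a(\rho),\qquad\text{so that }N(R)\le1+CR .
\]
Given $R\ge\exp(4)$ and $x_0\in\R^3$, set $T=R^{5/4}$, $\ell=\log(T/R)\ge1$, and
\[
\eta(x)=\min\Bigl\{1,\ \frac1\ell\log^+\frac{2T}{|x-x_0|}\Bigr\}.
\]
This cutoff equals $1$ in $B_{2R}(x_0)$ and vanishes outside $B_{2T}(x_0)$.

\emph{Step 1.} We claim that
\begin{equation}\label{square}
Q(\eta w)\le C\,N(T)^2 .
\end{equation}
We may take $x_0=0$. Write $N=N(T)$. For all $x$ and $\rho$,
\begin{equation}\label{mass}
\int_{B_\rho(x)}|w|\le N\max\{\rho^2,\rho^3/T\}.
\end{equation}
By symmetry, it is enough to integrate over $|x|\le|z|$ in \eqref{id1}. In that region $\delta\eta=0$ unless $|x|<2T$. Moreover, with $r=r(x)=\max\{|x|,R\}$,
\[
|\delta\eta|\le\ell^{-1}\log\bigl(1+|z-x|/r\bigr).
\]
Therefore
\begin{gather*}
Q(\eta w)\le\ell^{-2}\int_{B_{2T}}|w(x)|\,G(x)\,dx,\\
G(x)=\int\log^2\bigl(1+|y|/r\bigr)\,|w(x+y)|\,K(y)\,dy .
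\end{gather*}

We have $K(y)\le C(1+|y|)^{-4}+K_*(y)$. The term $K_*$ and the region $|y|\le1$ contribute at most $Cr^{-2}$ to $G(x)$. By \eqref{mass} and $r\le2T$, the remaining contribution of the annulus $2^{j-1}<|y|\le2^j$ is at most
\[
CN\log^2(1+2^j/r)\,2^{-4j}\max\{2^{2j},2^{3j}/r\}.
\]
Each of the terms with $2\le2^j\le r$ is bounded by $CNr^{-2}$, and there are at most $C\ell$ of them. The terms with $2^j>r$ add up to at most $CNr^{-2}$. Thus $G(x)\le CN\ell\,r(x)^{-2}$.

A dyadic decomposition and \eqref{mass} also give $\int_{B_{2T}}|w|\,r^{-2}\le CN\ell$. This proves \eqref{square}.

\emph{Step 2.} For the present $k$ we have $d\mu=4\lambda\rho^3(1+\rho)^{-5}d\rho$. Suppose that $Ra(R)\ge2C_0$, and let $d=C_0/a(R)$. Then $d\ge c$ and $[d,2d]\subset[C_0/a(R),R]$. Hence the last interval has $\mu$-measure at least $c/d$, that is, at least a constant multiple of $a(R)$. Lemma \ref{lower} and \eqref{square}, with $x_0=x_R$, give
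\[
\bigl(R\,a(R)\bigr)^3\le C\,N(R^{5/4})^2 .
\]
This bound is trivial if $Ra(R)<2C_0$ or $R<\exp(4)$. Since $N$ is nondecreasing, there is $C_2$ such that
\begin{equation}\label{iter}
N(R)^3\le C_2\,N(R^{5/4})^2\qquad\text{for all }R\ge1 .
\end{equation}

\emph{Step 3.} Fix $R\ge1$ and let $\beta_j=\log\bigl(N(R^{(5/4)^j})/C_2\bigr)$. By \eqref{iter}, $\beta_{j+1}\ge\frac32\beta_j$. On the other hand, the linear bound on $N$ gives $\beta_j\le C+(5/4)^j\log R$. Hence $\beta_0\le0$, that is, $N\le C_2$ everywhere.

Now \eqref{square}, with $x_0=0$ and $R\to\infty$, provides cutoffs satisfying \eqref{null}. Since $e$ was arbitrary, Proposition \ref{step1} finishes the proof.
\end{proof}

\section{Monotone solutions in dimension three}\label{s4}

Throughout this section the assumptions of Theorem \ref{thm3} are in force. We verify \eqref{growth} by the sliding method of \cite{AC,AAC}; nonlocal energy estimates of this type appear in \cite{FG,FaS}. To handle an arbitrary $f$ we slide a truncation of the solution, an idea related to the calibrations of \cite{AAC,CEF}.

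Let $F'=-f$. Given $R\ge1$ and $x_0\in\R^3$, let $\phi(x)=\min\{1,(R+1-|x-x_0|)^+\}$, and define
\[
E(v)=\int\phi(x)\Bigl\{\frac14\int\bigl(v(x)-v(z)\bigr)^2K(x-z)\,dz+F(v(x))\Bigr\}dx .
\]

\begin{lem}\label{slide}
Let $v$ be a solution with $\partial_ev\ge0$. Put $v^t=v(\cdot+te)$ and $v^{\pm\infty}=\lim_{t\to\pm\infty}v^t$, and let $\gamma\in\R$. Then
\begin{gather}
|E(v)-E(v^{\pm\infty})|\le CR^2,\label{sl1}\\
E\bigl(\max\{v^{+\infty},\gamma\}\bigr)\le E\bigl(\max\{v^{-\infty},\gamma\}\bigr)+CR^2,\label{sl2}
\end{gather}
with $C$ independent of $R$ and $x_0$.
\end{lem}

\begin{proof}
Let $v_1,v_2\in W^{1,\infty}$ and $h=v_2-v_1$. We use the relations
\begin{gather*}
(\delta v_2)^2-(\delta v_1)^2\le2\,\delta v_2\,\delta h,\qquad
\phi(x)\,\delta h=\delta(\phi h)-h(z)\,\delta\phi,\\
F(v_2)-F(v_1)\le-f(v_2)h+Ch^2 .
\end{gather*}
They give
\begin{equation}\label{incr}
E(v_2)-E(v_1)\le\Bigl[\E(v_2,\phi h)-\int f(v_2)\,\phi h\Bigr]+C\int|h|\,\omega+C\int\phi h^2 .
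\end{equation}
Here $C$ depends on the $W^{1,\infty}$ norms of $v_1$ and $v_2$, and
\[
\omega(z)=\int\min\{1,|y|\}\,|\phi(z+y)-\phi(z)|\,K(y)\,dy .
\]
By the moment assumption,
\[
\int\omega\le\|\nabla\phi\|_{L^1}\int\min\{|y|,|y|^2\}K(y)\,dy\le CR^2 .
\]

If $v_1=v^{t'}$ and $v_2=v^t$, the bracket in \eqref{incr} vanishes by the equation.

If $v_1=\max\{v^{t'},\gamma\}$ and $v_2=\max\{v^t,\gamma\}$ with $t'<t$, the bracket is nonpositive. Indeed, the functions $g=v_2-v^t$ and $\phi h$ are nonnegative and their product is zero. So $\E(g,\phi h)\le0$ and $f(v_2)h=f(v^t)h$, and we use the equation for $v^t$.

Now add up \eqref{incr} along a partition of a bounded interval of values of $t$. In the first case we run through the partition in either direction, and in the second case in the increasing direction. By monotonicity, $\sum|h|\le2\|v\|_{L^\infty}$ pointwise. Also, $\sum\int\phi h^2$ tends to $0$ with the mesh, since $v$ is Lipschitz. This proves \eqref{sl1} and \eqref{sl2} with finite values of $t$ in place of $\pm\infty$. We conclude by dominated convergence.
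\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that $\partial_3u\ge0$ and $\partial_3u\not\equiv0$. By Lemma \ref{reg}(i), $u$ is stable.

\emph{Step 1.} The limits $\underline u$ and $\overline u$ of $u$ as $x_3\to-\infty$ and $x_3\to+\infty$ are solutions in $\R^3$ that do not depend on $x_3$. They are stable because $f'$ is continuous. As functions of $x'\in\R^2$, they solve \eqref{pb} with the kernel $\bar K(y')=\int K(y',t)\,dt$, whose symbol is $m(\theta',0)$. This kernel satisfies (K1). It also satisfies (K2), with $\bar k(r)=\int k(\sqrt{r^2+t^2})\,dt$ and with $\Lambda^2$ in place of $\Lambda$.

Test the stability inequality with $T^{-1/2}\xi(x')\zeta(x_3/T)$, where $\|\zeta\|_{L^2}=1$, and let $T\to\infty$. By Plancherel's theorem, $\underline u$ and $\overline u$ are stable in $\R^2$. By Theorem \ref{thm1}, each of them is constant or a monotone 1D function.

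\emph{Step 2.} Let $\gamma$ be a minimum point of $F$ on $[\inf u,\sup u]$, and normalize $F(\gamma)=0$. Then $E(\gamma)=0$. We claim that $E(u)\le CR^2$. By \eqref{sl1}, it is enough to prove this bound for one of $\underline u$, $\overline u$.

Suppose first that $\inf v\le\gamma\le\sup v$, where $v$ is one of $\underline u$, $\overline u$. By Step 1, Lemma \ref{slide} applies to $v$ in a direction for which $v^{-\infty}=\inf v$ and $v^{+\infty}=\sup v$. Hence
\[
E(v)\le E(\sup v)+CR^2\le E(\gamma)+CR^2=CR^2 .
\]
Otherwise, since $\inf\underline u=\inf u$ and $\sup\overline u=\sup u$, we have $\underline u<\gamma<\overline u$ everywhere. Then \eqref{sl2}, applied to $u$, gives $E(\overline u)\le E(\gamma)+CR^2$. The claim is proved.

\emph{Step 3.} Since $F(u)\ge0$, we obtain $\int_{B_R(x_0)}D\le CR^2$ uniformly in $x_0$. The moment assumption gives $\int_{|y|>R}K\le C/R$. Thus \eqref{growth} holds. If $K_*\not\equiv0$, then (K3) holds, and \eqref{growth2} follows from Lemma \ref{reg}(iii). Propositions \ref{step2} and \ref{step1} now show that $u$ is 1D.
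\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{reg}(ii), $u$ is Lipschitz. In general, (K2) holds with $k(r)=\lambda r^{-n-2s}$ and $K_*\equiv0$. For $n=3$ and $s=\frac12$, it also holds with $k(r)=\lambda(1+r)^{-4}$ and $K_*=K\mathbf 1_{B_1}$. Cases (i) and (ii) follow from Theorems \ref{thm1} and \ref{thm2}. Case (iii) follows from (ii) if $s=\frac12$, and from Theorem \ref{thm3} if $s>\frac12$.
\end{proof}

\section{Positivity and regularity}\label{s5}

We use the following standard facts; see \cite{Sato}. Under (K1) there are probability measures $p_t$, $t\ge0$, with Fourier transform $\exp(-tm)$. If $K$ is written as a sum of two nonnegative even kernels, then $p_t$ is the convolution of the corresponding measures. If $v$ is smooth and bounded, with bounded derivatives, then $\frac d{dt}\,p_t*v=-p_t*Lv$. By mollification, it follows that
\begin{equation}\label{duhamel}
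v=p_t*v+\int_0^tp_{t'}*g\,dt'
\end{equation}
whenever $v,g\in L^\infty$ and $Lv=g$ in the sense of distributions.

\begin{lem}\label{reg}
Assume {\rm(K1)}.
\begin{itemize}
\item[(i)] Let $V,\varphi\in L^\infty$ satisfy $L\varphi=V\varphi$, with $\varphi\ge0$ and $\varphi\not\equiv0$. Then $\varphi>0$ a.e., and $\E(\xi,\xi)\ge\int V\xi^2$ for all $\xi\in C_c^\infty$. In particular, monotone solutions of \eqref{pb} are stable.
\item[(ii)] If {\rm(K3)} holds, every bounded distributional solution $u$ of \eqref{pb} is Lipschitz.
\item[(iii)] In the situation of {\rm(ii)}, for all $R>0$,
\[
\sup_{x_0}\int_{B_R(x_0)}|\nabla u|^2\le C\sup_{x_0}\int_{B_R(x_0)}D .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $M=\|V\|_{L^\infty}$. Since $L\varphi_\rho\ge-M\varphi_\rho$, Gronwall's inequality gives $p_1*\varphi_\rho\le\exp(M)\varphi_\rho$. Hence $p_1*\varphi\le\exp(M)\varphi$ a.e.

The kernel $J=\min\{K,1\}$ is even, bounded and integrable. So $J*J$ is continuous and positive at the origin, and $\sum_{j\ge1}J^{*j}/j!$ is positive everywhere. The measure $p_1$ is the convolution of a probability measure with
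\[
\exp(-\|J\|_{L^1})\sum_{j\ge0}J^{*j}/j!\,.
\]
Therefore $p_1*\varphi>0$, and $\varphi>0$ a.e.

Next, the elementary inequality $\delta\varphi_\rho\,\delta(\xi^2/\varphi_\rho)\le(\delta\xi)^2$ gives
\[
\int\frac{(V\varphi)_\rho}{\varphi_\rho}\,\xi^2=\E(\varphi_\rho,\xi^2/\varphi_\rho)\le\E(\xi,\xi).
\]
The quotient on the left is bounded by $M$ and tends to $V$ a.e. as $\rho\to0$. This proves the inequality. For a monotone solution, take $\varphi=\partial_eu$.

(ii) The symbol $m_0$ of the kernel $\lambda|y|^{-n-2s}\mathbf 1_{B_{r_0}}$ is smooth, its derivatives grow at most polynomially, and $m_0(\theta)\ge c|\theta|^{2s}$ for large $|\theta|$. Thus, for $t>0$, $p_t$ is the convolution of a probability measure with a Schwartz function $q_t$.

Let $M$ bound $|f'|$ on $[\inf u,\sup u]$, and fix $t>0$ with $tM\le\frac12$. By \eqref{duhamel},
\[
\|u(\cdot+y)-u\|_{L^\infty}\le|y|\,\|\nabla q_t\|_{L^1}\|u\|_{L^\infty}+\tfrac12\|u(\cdot+y)-u\|_{L^\infty}.
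\]
Hence $u$ is Lipschitz.

(iii) Let $\|g\|_R=\sup_{x_0}\|g\|_{L^2(B_R(x_0))}$. Convolution with a probability measure does not increase this norm. Applying \eqref{duhamel} to $w=\partial_eu$, with $t$ as above, we get
\[
\|w\|_R\le2\|q_t*w\|_R\le2\int\|u(\cdot-y)-u\|_R\,|\nabla q_t(y)|\,dy .
\]
Let $|y|\le r_0/2$. We average the inequality
\[
\bigl(u(x+y)-u(x)\bigr)^2\le2\bigl(u(x+y)-u(z)\bigr)^2+2\bigl(u(z)-u(x)\bigr)^2
\]
over $z\in B_{r_0/2}(x)$. Since $K\ge c$ in $B_{r_0}$, the left-hand side is at most $C\bigl(D(x+y)+D(x)\bigr)$. By the triangle inequality,
\[
\|u(\cdot+y)-u\|_R\le C(1+|y|)\,\|\sqrt D\|_R\qquad\text{for all }y\in\R^n .
\]
As $q_t$ is a Schwartz function, $\|w\|_R\le C\|\sqrt D\|_R$.
\end{proof}

\end{document}
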